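\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rm}{\R^{n\times n}}
\newcommand{\Rp}{\R^{n\times n}_+}
\newcommand{\id}{\mathrm{id}}
\newcommand{\md}{\,\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\A}[1]{\langle#1\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{center}
{\LARGE\bf Truncation by homeomorphisms and Young measures\\[1mm] supported on matrices with positive determinant}
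\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove a version of Lipschitz truncation which restores injectivity and orientation, in every dimension $n\ge2$ and with a linear estimate. It yields a complete description of the Young measures generated by gradients of orientation-preserving homeomorphisms that are bounded in $W^{1,p}$ together with their inverses, for all $n<p\le\infty$. No new notion of quasiconvexity is needed. It is necessary and sufficient that the classical conditions of Kinderlehrer and Pedregal hold, that the underlying map be injective, and that the measure satisfy the natural moment or support condition. As a consequence, every $W^{1,p}$-quasiconvex stored energy with the corresponding growth, which forces blow-up as the determinant tends to zero, is an increasing limit of finite quasiconvex functions.
\end{abstract}

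\section{Introduction}

Stable states of a hyperelastic body occupying a domain $\Omega\subset\R^n$ are found by minimizing
\begin{equation}\label{J}
J(y):=\int_\Omega W(\nabla y(x))\md x
\end{equation}
under boundary conditions. Since matter cannot penetrate itself, the deformation $y$ should be injective and preserve orientation, and the stored energy should satisfy
\begin{equation}\label{blowup}
W(A)\to+\infty\ \text{ as }\det A\to0_+,\qquad W(A)=+\infty\ \text{ if }\det A\le0 .
\end{equation}

Ball's theory \cite{ball77,ball81} meets these requirements when $W$ is polyconvex. Materials that form microstructure are instead studied through quasiconvex envelopes \cite{dacorogna} and gradient Young measures \cite{kp91,kp94,pedregal}. These tools were designed for finite integrands of polynomial growth, and the maps behind them may fold and overlap. One would like to know whether this matters. \emph{Does the unconstrained theory contain microstructures, made only of matrices with positive determinant, which no sequence of homeomorphisms can produce?}

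Bene\v sov\'a, Kru\v z\'\i k and Path\'o \cite{bkp} proposed to approach \eqref{blowup} by controlling the inverse along with the deformation gradient. They characterized the measures generated by gradients that are uniformly bounded together with their matrix inverses, using Jensen's inequality for a modified envelope. As they point out, their construction reverses orientation on small sets, so it cannot retain $\det\nabla y>0$. We follow their proposal and measure the inverse on the deformed configuration. For $n<p<\infty$ put
\begin{equation}\label{G}
G(A):=|A|^p+|A^{-1}|^p\det A\ \text{ if }\det A>0,\qquad G(A):=+\infty\ \text{ otherwise.}
\end{equation}
The integral of $G(\nabla y)$ is then $\|\nabla y\|_{L^p(\Omega)}^p+\|\nabla y^{-1}\|^p_{L^p(y(\Omega))}$. We consider continuous $W:\Rm\to[0,+\infty]$ such that, for some $c,\tilde c>0$,
\begin{equation}\label{growth}
c\,G(A)-\tilde c\le W(A)\le\tilde c\,G(A).
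\end{equation}
This implies \eqref{blowup}. For $p\ge2n$ it is the growth condition singled out in \cite{bk}.

We show that in this setting the answer to the question is no. If gradients of \emph{arbitrary} maps generate a measure with finite $G$-moment, and if their weak limit in $W^{1,p}$ is injective, then a subsequence can be made into homeomorphisms by changes on sets of vanishing measure. If the measure is supported in a compact set of matrices with positive determinant, the homeomorphisms and their inverses have uniformly bounded gradients.

Results which read a nonconvex constraint off the support of the measure were obtained by Astala and Faraco \cite{af} for planar quasiregular maps, and by Koumatos, Rindler and Wiedemann \cite{krw} for the constraint $\det\nabla y>0$ with $p<n$. The latter work does not address injectivity, and its convex integration cannot succeed for $p\ge n$. Bene\v sov\'a and Kru\v z\'\i k \cite{bk} characterized the measures generated by planar bi-Lipschitz maps. They test with a new class of functions, so the relation to the classical conditions remained undecided even there. Planar quasiconformal maps are treated in \cite{bka}. Conti and Dolzmann \cite{cd} relaxed energies satisfying \eqref{blowup} under the assumption that the quasiconvex envelope is polyconvex.

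Our result also bears on the meaning of quasiconvexity under \eqref{blowup}, which is at issue in Problem~1 of \cite{ball02}. One can test Jensen's inequality with Sobolev maps \cite{bm} or with gradient Young measures \cite{pedregal94}, or one can require that $W$ be an increasing limit of finite quasiconvex functions \cite{bj}. For general extended-valued integrands the first notion is strictly weaker than the other two; see \cite{afgkk} for a discussion and for positive results on particular planar energies. We prove that all three agree under \eqref{growth}.

The proofs rest on a truncation theorem in the spirit of Acerbi and Fusco \cite{acerbi} and Zhang \cite{zhang}. On each Whitney cube of the set where a maximal function is large, compactness provides a homeomorphism close to the given map. These homeomorphisms have to be glued. For bi-Lipschitz maps this is possible by work of Sullivan \cite{sullivan} and Tukia and V\"ais\"al\"a \cite{tv81}. We prove a gluing theorem for Sobolev maps. Its cost is a nonlinear function of the energy, which by itself would be useless for truncation. However, one homeomorphism can serve a large cluster of cubes, and for randomly chosen clusters the cost is paid only on an arbitrarily small fraction of the volume.

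Several ingredients are borrowed. Pulling a map back by an immersion, and wrapping it up into a periodic map, go back to Kirby and Edwards \cite{ek}; refinement towards the boundary is Sullivan's idea \cite{sullivan}. Our immersion is an explicit form of holonomic approximation \cite{em}, built with a labyrinth as in \cite{jx}. Collapsing cells to points is Brown's device \cite{brown}. Averaging compositions over translations is taken from \cite{cd}, gluing along colored Whitney cubes from \cite{tv82}, and random grids from \cite{ntv}.

Section~\ref{main} states the results. Section~\ref{aux} develops the gluing, and Section~\ref{proofs} contains the proofs of the main theorems.

Throughout, $n\ge2$, $\Omega$ is a bounded Lipschitz domain, $|A|$ is the operator norm and $\Rp:=\{\det A>0\}$. Sobolev maps are identified with their continuous representatives. We write $K_\delta:=\{x;\ \dist(x,K)<\delta\}$, $\|x\|:=\max_i|x_i|$ and $\tau_\xi(x):=x+\xi$, and we often omit the composition sign. For a ball or cube $Q$, $aQ$ is the open concentric copy scaled by $a$. The constants $c,C>0$ may change from line to line.

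\subsection{Young measures}

A Young measure is a weakly* measurable family $\nu=\{\nu_x\}_{x\in\Omega}$ of probability measures on $\Rm$. It is generated by $\{Y_k\}$ if $f(Y_k)$ converges weakly* in $L^\infty(\Omega)$ to $\A{\nu_x,f}:=\int f\md\nu_x$ for all $f\in C_0(\Rm)$. Changing $Y_k$ on sets of vanishing measure does not affect this. For lower semicontinuous $f:\Rm\to[0,+\infty]$ and measurable $O\subset\Omega$ one then has
\begin{equation}\label{lsc}
\int_O\A{\nu_x,f}\md x\le\liminf_{k\to\infty}\int_Of(Y_k)\md x .
\end{equation}
For Carath\'eodory integrands that are equi-integrable along the sequence, the integrals converge to the left-hand side \cite{pedregal}.

By the theorem of Kinderlehrer and Pedregal \cite{kp91,kp94}, for $1<p<\infty$ the measure $\nu$ is generated by gradients of a sequence $u_k\wto y$ in $W^{1,p}(\Omega;\R^n)$ if and only if $\int_\Omega\A{\nu_x,|\cdot|^p}\md x<\infty$ and, for a.e.\ $x\in\Omega$,
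\begin{align}
\nabla y(x)&=\int_{\Rm}A\,\nu_x(\mathrm dA),\label{kp1}\\
f(\nabla y(x))&\le\A{\nu_x,f}\quad\text{for all quasiconvex $f:\Rm\to\R$ with }|f|\le C(1+|\cdot|^p).\label{kp2}
\end{align}
For $p=\infty$ the convergence is weak*, the supports must lie in a fixed compact set, and the growth restriction on $f$ is dropped.

We also use the decomposition lemma \cite{fmp}. A bounded sequence in $W^{1,p}(\Omega;\R^n)$, $1<p<\infty$, has a subsequence which agrees, off sets of vanishing measure, with a bounded sequence $\{u_k\}$ for which $\{|\nabla u_k|^p\}$ is equi-integrable.

\section{Main results}\label{main}

For $n<p\le\infty$ let
\[
\cH^p(\Omega):=\{y\in W^{1,p}(\Omega;\R^n);\ y\text{ is injective},\ \det\nabla y>0\text{ a.e.},\ y^{-1}\in W^{1,p}(y(\Omega);\R^n)\}.
\]
A sequence is bounded in $\cH^p(\Omega)$ if the Sobolev norms of the maps and of their inverses are bounded.

\begin{theorem}\label{THM1}
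Let $n<p<\infty$. A Young measure $\nu$ is generated by gradients of a bounded sequence in $\cH^p(\Omega)$ if and only if \eqref{kp1} and \eqref{kp2} hold with an injective $y\in W^{1,p}(\Omega;\R^n)$ and
\begin{equation}\label{moment}
\int_\Omega\A{\nu_x,G}\md x<\infty .
\end{equation}
In that case, let $u_k\wto y$ in $W^{1,p}(\Omega;\R^n)$ be any sequence whose gradients generate $\nu$. Along a subsequence there are $y_k\in\cH^p(\Omega)$ such that $\{G(\nabla y_k)\}$ is equi-integrable and
\begin{equation}\label{lusin}
|\{y_k\ne u_k\}|\to0,\qquad y_k=y\text{ near }\partial\Omega,\qquad y_k(\Omega)=y(\Omega).
\end{equation}
\end{theorem}

\begin{theorem}\label{THM2}
A Young measure $\nu$ is generated by gradients of a bounded sequence in $\cH^\infty(\Omega)$ if and only if \eqref{kp1} and \eqref{kp2} hold for $p=\infty$ with an injective $y\in W^{1,\infty}(\Omega;\R^n)$, and a compact subset of $\Rp$ contains $\supp\nu_x$ for a.e.\ $x$. In that case, for any generating sequence $u_k\stackrel*\wto y$ in $W^{1,\infty}(\Omega;\R^n)$ there is, along a subsequence, a bounded sequence $\{y_k\}\subset\cH^\infty(\Omega)$ satisfying \eqref{lusin}.
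\end{theorem}

\begin{remark}
For homogeneous measures injectivity is automatic, because $y$ is affine and $\det\nabla y=\A{\nu,\det}>0$. For example, every homogeneous gradient Young measure on finitely many wells $\mathrm{SO}(n)U_i\subset\Rp$ is generated by uniformly bi-Lipschitz homeomorphisms with affine boundary values.
\end{remark}

Both theorems follow from a statement about a single map. Fix $n<p<\infty$. For $b\in[1,+\infty]$ and $\Lambda\ge1$ put
\[
G^b(A):=\begin{cases}G(A)&\text{if }G(A)\le b,\\+\infty&\text{otherwise,}\end{cases}
\qquad G^b_\Lambda(A):=\min\{G^b(A),\Lambda(1+|A|^p)\}.
\]
Thus $G^b_\Lambda$ charges only a finite price for reversing orientation. The choice $b=+\infty$ leads to Theorem~\ref{THM1}, and finite $b$ to Theorem~\ref{THM2}.

\begin{theorem}[Truncation]\label{THM3}
There are $c_0,C_0>0$ depending only on $n$ with the following property. Given $\lambda\ge1$ and $b\in[1,+\infty]$, there are $\Lambda>2\lambda$, $\e>0$ and $b'\in[1,+\infty]$, depending only on $n,p,\lambda,b$, with $b'$ finite if $b$ is, such that the following holds.

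Let $O\subset\R^n$ be open, let $X$ be compact with $X_R\subset O$, and let $u,y\in W^{1,p}_{\rm loc}(O;\R^n)$ agree outside $X$. Suppose that $y$ is injective and $G(\nabla y)\le b$ a.e. Put
\[
g:=G^b_\Lambda(\nabla u)+G(\nabla y),\qquad\Theta:=\int_{\{g>\lambda\}}g\md x,
\]
and assume $|u-y|\le\e R$ and $\Theta\le c_0\lambda R^n$. Then there are a homeomorphism $v:O\to y(O)$ of class $W^{1,p}_{\rm loc}$ and an open set $U\subset O$ such that $v=y$ outside $X_{R/2}$, $G(\nabla v)\le b'$ a.e., and
\begin{equation}\label{trunc}
v=u\text{ in }O\setminus U,\qquad G(\nabla v)=G^b_\Lambda(\nabla u)\text{ a.e.\ in }O\setminus U,\qquad\lambda|U|+\int_UG(\nabla v)\md x\le C_0\Theta .
\end{equation}
\end{theorem}

It is essential that $C_0$ does not depend on $\lambda$. On the whole space the smallness assumptions disappear.

\begin{corollary}\label{COR}
For every compact $S\subset\Rp$ there is $L=L(n,p,S)$ with the following property. If $A\in S$ and $u\in W^{1,p}_{\rm loc}(\R^n;\R^n)$ equals $Ax$ outside a compact set, then there is an $L$-bi-Lipschitz homeomorphism $v$ of $\R^n$, equal to $Ax$ outside a compact set, with
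\[
|\{u\ne v\}|+\int_{\R^n}|\nabla u-\nabla v|^p\md x\le L\int_{\{\nabla u\notin S\}}(1+|\nabla u|^p)\md x .
\]
\end{corollary}

We turn to stored energies. Let $W_j:=\min\{W,j(1+|\cdot|^p)\}$, let $QW_j$ be its usual quasiconvex envelope, and put
\[
Q_pW(A):=\inf\Big\{\int_{(0,1)^n}W(A+\nabla\varphi)\md x;\ \varphi\in W^{1,p}_0((0,1)^n;\R^n)\Big\}.
\]
Following \cite{bm}, $W$ is $W^{1,p}$-quasiconvex if $Q_pW=W$.

\begin{theorem}\label{THM4}
Let $n<p<\infty$ and let $W:\Rm\to[0,+\infty]$ be continuous and satisfy \eqref{growth}.
\begin{itemize}
\item[(a)] $QW_j$ increases pointwise to $Q_pW$.
\item[(b)] The following are equivalent: {\rm(1)} $W$ is $W^{1,p}$-quasiconvex; {\rm(2)} $W$ is an increasing limit of nonnegative finite quasiconvex functions of $p$-growth; {\rm(3)} $W$ satisfies Jensen's inequality for every homogeneous $W^{1,p}$ gradient Young measure; {\rm(4)} $J$ is sequentially weakly lower semicontinuous on $W^{1,p}(\Omega;\R^n)$.
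\item[(c)] Let $\Omega\Subset\tilde\Omega$ and $y_0\in\cH^p(\tilde\Omega)$. With $y$ ranging over $y_0+W^{1,p}_0(\Omega;\R^n)$,
\[
\lim_{j\to\infty}\ \inf_y\int_\Omega W_j(\nabla y)\md x=\inf_yJ(y)=\min_y\int_\Omega Q_pW(\nabla y)\md x .
\]
\end{itemize}
\end{theorem}

\begin{remark}
The method needs the same exponent for a map and for its inverse. The growth $|A|^p+|A^{-1}|^p$ of \cite{bkp} is therefore covered only with a change of class: for measures concentrated on $\Rp$ and $p>2n-2$, a finite moment of this kind gives \eqref{moment} with the exponent $p-n+2$. We do not treat $p\le n$ or incompressibility. We also do not claim that Lipschitz test functions suffice in the definition of $Q_pW$.
\end{remark}

\section{Auxiliary results}\label{aux}

In this section $n<p<\infty$ and $\alpha:=1-n/p$. Dependence of constants on $n$ and $p$ is not displayed.

\subsection{Maps of finite energy}

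For $A,B\in\Rp$ we have
\begin{equation}\label{alg}
G(AB)\le G(A)G(B),\qquad G(A^{-1})\det A=G(A).
\end{equation}
The two terms of $G(A)$ are at least $(\det A)^{p/n}$ and $(\det A)^{1-p/n}$, respectively. Hence $G$ is continuous with values in $[1,+\infty]$, and its finite sublevel sets are compact in $\Rp$. Moreover $G(A)=|A|^p+\Gamma(\cof A,\det A)$, where $\Gamma(B,d):=\max\{|B|^pd^{1-p},d^{1-p/n}\}$ for $d>0$ and $\Gamma:=+\infty$ otherwise. The function $\Gamma$ is convex and lower semicontinuous. If $u_k\wto y$ in $W^{1,p}$ and $\{\nabla u_k\}$ generates $\nu$, weak continuity of minors therefore gives
\begin{equation}\label{jensen}
G(\nabla y(x))\le\A{\nu_x,G}\quad\text{for a.e.\ }x .
\end{equation}

The \emph{energy} of a continuous map $w$ on an open set $O$ is $E(w,O):=\int_OG(\nabla w)\md x$ if $w\in W^{1,p}_{\rm loc}(O;\R^n)$, and $+\infty$ otherwise. By \eqref{lsc} and \eqref{jensen} it is lower semicontinuous under locally uniform convergence, so it is measurable along the continuous families used below. We call $w$ \emph{admissible} if its energy is finite. Note that $|O|\le E(w,O)$.

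Admissible maps satisfy the area formula, and preimages of null sets under them are null \cite{fg}. Composition on either side with an orientation-preserving $L$-bi-Lipschitz map thus obeys the chain rule and multiplies the energy by at most $C(L)$.

We shall use two standard removability facts. Isolated points are removable for continuous maps with gradient in $L^p$. Further, if $\varphi\in W^{1,p}_{\rm loc}(U)$, $\nabla\varphi\in L^p(U)$ and $|\varphi|\le C\dist(\cdot,\R^n\setminus U)$, then the extension of $\varphi$ by zero lies in $W^{1,p}_{\rm loc}(\R^n)$.

The first lemma is a local form of Ball's invertibility theorem \cite{ball81}.

\begin{lemma}\label{degree}
Let $w$ be admissible on $O$, let $O'\Subset O$ be open, and let $V$ be a ball disjoint from $w(\partial O')$. If $\deg(w,O',V)=0$, then $w(O')\cap V=\emptyset$. If the degree is $1$, then $w$ maps $O'\cap w^{-1}(V)$ homeomorphically onto $V$, and the inverse $\psi$ is admissible with $\nabla\psi=(\nabla w)^{-1}\circ\psi$.
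\end{lemma}

\begin{proof}
Since $\det\nabla w>0$ a.e., almost every point of $V$ has exactly $\deg(w,O',V)$ preimages in $O'$ \cite{fg}. If the degree is $0$, the open set $O'\cap w^{-1}(V)$ is null, hence empty. If it is $1$, then $V\subset w(O')$; let $\psi(z)$ be the a.e.\ unique preimage of $z$. For $\varphi\in C_c^\infty(V)$ the area formula and the Piola identity give
\[
\int_V\psi_i\,\partial_j\varphi=\int_{O'}x_i\,(\partial_j\varphi)(w)\det\nabla w=-\int_{O'}\varphi(w)(\cof\nabla w)_{ji}=-\int_V\varphi\,\big((\nabla w)^{-1}\big)_{ij}\circ\psi .
\]
By \eqref{alg}, $\int_VG(\nabla\psi)<\infty$. So $\psi$ has a continuous representative. It satisfies $\psi\circ w=\id$ almost everywhere, hence everywhere, on $O'\cap w^{-1}(V)$.
\end{proof}

In particular, the inverse of an admissible embedding is admissible and has the same energy, and $\cH^p(\Omega)$ is the set of admissible embeddings of $\Omega$. If $h$ is an embedding with $E(h,O)\le M$, then with $\omega(t):=CM^{1/p}t^\alpha$ we have
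\begin{equation}\label{holder}
h(B(x,t))\subset B(h(x),\omega(t)),\qquad h(B(x,\omega(t)))\supset B(h(x),t),
\end{equation}
each inclusion being valid when the ball on its left lies in $O$. The first is Morrey's inequality. For the second, apply the first to $h^{-1}$ on the largest ball about $h(x)$ contained in $h(B(x,\omega(t)))$.

\begin{lemma}\label{stable}
{\rm(a)} Given $M,\delta>0$, there is $\e>0$ with the following property. Let $K$ be compact, let $h$ be an embedding with $E(h,K_\delta)\le M$, and let $w$ be admissible on $K_\delta$ with $|w-h|\le\e$. Then $w$ is injective on $K$ and $h(K)\subset w(K_{\delta/2})$.

{\rm(b)} If $h$ and $w$ are locally admissible on $O$, agree outside a compact subset, and $h$ is injective, then $w$ is a homeomorphism of $O$ onto $h(O)$.
\end{lemma}

\begin{proof}
(a) Let $\omega(3\e)=\delta/2$. For $x\in K$, \eqref{holder} and homotopy invariance give $\deg(w,K_{\delta/2},\cdot)=1$ on $B(h(x),2\e)$. This ball contains $h(x)$ and $w(x)$, so Lemma~\ref{degree} applies.

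(b) For large $O'\Subset O$ the degree of $w$ is $1$ on $h(O')$ and $0$ outside $h(\overline{O'})$. Apply Lemma~\ref{degree} and exhaust $O$.
\end{proof}

A composition of admissible maps need not be admissible, but it becomes so when a generic translation is inserted. Below, $\fint\cdot\md\xi$ is the mean over $|\xi|<\sigma$.

\begin{lemma}\label{compose}
Let $f$ be admissible on $O_1$ and $h$ on $O$. Let $\rho$ be a Lipschitz function on $\R^n$, positive on $h(O)$, with $\sigma\operatorname{Lip}\rho\le1/2$. Assume that $w_\xi:=f(h+\rho(h)\xi)$ is defined on $O$ for $|\xi|\le\sigma$. Then $w_\xi\in W^{1,p}_{\rm loc}(O;\R^n)$ for a.e.\ $\xi$, and for a.e.\ $x$
\[
\fint G(\nabla w_\xi(x))\md\xi\le C\big(\sigma\rho(h(x))\big)^{-n}E(f,O_1)\,G(\nabla h(x)).
\]
In particular, for $\rho\equiv1$,
\begin{equation}\label{generic}
\fint E(f\tau_\xi h,O)\md\xi\le C\sigma^{-n}E(f,O_1)E(h,O).
\end{equation}
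\end{lemma}

\begin{proof}
The chain rule would give $\nabla w_\xi=\nabla f(h+\rho(h)\xi)\,(I+\xi\otimes\nabla\rho(h))\,\nabla h$. The estimate for this expression follows from \eqref{alg} and the substitution $z=h(x)+\rho(h(x))\xi$. To justify the formula, approximate $f$ in $W^{1,p}_{\rm loc}$ by smooth maps, for which it holds. By the same substitution, the corresponding expressions converge in $L^p(B(0,\sigma)\times O')$ for each $O'\Subset O$. A subsequence thus converges in $L^p_{\rm loc}(O)$ for a.e.\ $\xi$.
\end{proof}

\subsection{An immersion with holes}

The next lemma gives a local homeomorphism $\theta$ which magnifies more and more towards the boundary of an open set. Pulling back by $\theta$ turns a small displacement into one that vanishes at the boundary. The price is that $\theta$ is undefined inside a family of disjoint cubes.

\begin{lemma}\label{immersion}
There are $\kappa\in(0,1/10)$ and $L\ge1$, depending only on $n$, with the following property. Let $K\ne\emptyset$ be compact and put
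\[
D:=K_6,\qquad r(x):=\min\{1,\dist(x,\R^n\setminus D)\},\qquad B_x:=B(x,\kappa r(x)).
\]
There are a family of open axis-parallel cubes $H$, called holes, locally finite in $D$, and, with $Z:=D\setminus\bigcup H$, a map $\theta:\bigcup_{x\in Z}B_x\to K_7$ such that
\begin{itemize}
\item[(a)] the cubes $(1+\kappa)H$ are disjoint subsets of $D\setminus K_2$, and $r/L\le\diam H\le r/10$ on $(1+\kappa)H$;
\item[(b)] $\theta=\id$ on $K_2$;
\item[(c)] for each $x\in Z$, $r(x)\theta|_{B_x}$ is an orientation-preserving $L$-bi-Lipschitz embedding.
\end{itemize}
\end{lemma}

\begin{proof}
All constants in this proof depend only on $n$. Write $d:=\dist(\cdot,\R^n\setminus D)$.

\emph{Step 1. A staircase.} Fix a coordinate $x_j$ and let $x'\in\R^{n-1}$ collect the others. The $n$ open sets $\frac in(1,\dots,1)+\Z^{n-1}+(0,1)^{n-1}$, $i=1,\dots,n$, cover $\R^{n-1}$. Take a smooth periodic partition of unity $\{\psi_i\}$ subordinate to them and put
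\[
f_j(x):=\eta\sum_{i=1}^n\psi_i(x')\lfloor x_j/\eta+i/n\rfloor .
\]
A \emph{plate} is a set $(\supp\psi_i\cap Q')\times\{t\}$, where $Q'$ is an open unit cube of the $i$-th grid and $t\in\eta(\Z-i/n)$. It is a compact subset of its \emph{box} $Q'\times(t-\frac\eta{2n},t+\frac\eta{2n})$, and the boxes are pairwise disjoint. We have $|f_j-x_j|\le\eta$. Off the plates $f_j$ is smooth, and $|\nabla f_j|\le C\eta$ because $\sum\nabla\psi_i=0$. Fix $\eta\le1$ so that $|\nabla f_j|\le1/(8n)$ there.

\emph{Step 2. An immersion off the plates.} Let $\{\chi_k\}_{k\ge0}$ be a Lipschitz partition of unity on $D$, with $\chi_k$ supported in $A_k:=\{2^{-k-2/3}\le r\le2^{-k+2/3}\}$ and $|\nabla\chi_k|\le C2^k$. Take $2n$ small numbers $\ell_{j,e}$, $1\le j\le n$, $e\in\{0,1\}$. Put $s_{jk}:=\ell_{j,e}2^{-k}$ for $k\equiv e$ modulo $2$, and define
\[
\pi_j(x):=\sum_k\chi_k(x)\,s_{jk}f_j(x/s_{jk}),\qquad\theta_0(x):=x+\Big(\frac1{r(x)}-1\Big)(x-\pi(x)).
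\]
The family $(j,e)$ consists of the plates of $f_j(\cdot/s_{jk})$, $k\equiv e$, which meet $A_k\cap\{d\le1\}$. Let $P$ be the union of the plates of all $2n$ families. Then $\theta_0=\id$ on $\{d\ge1\}$, and $\theta_0$ is locally Lipschitz on the open set $D\setminus P$.

If the $\ell_{j,e}$ are small, the boxes of any one family are pairwise disjoint and lie in $\{0<d<2\}$. Also $|\pi-\id|\le r/4$, and the pointwise gradient satisfies $|\nabla\pi|\le1/4$ a.e. Consequently $|\theta_0-\id|\le1/4$ and
\begin{equation}\label{theta0}
|r\nabla\theta_0-I|=\big|(1-r)\nabla\pi+r^{-1}(x-\pi)\otimes\nabla r\big|\le\tfrac12\quad\text{a.e.\ in }D\setminus P .
\end{equation}

\emph{Step 3. Moving a skeleton off the plates.} Tile $D$ by the maximal closed dyadic cubes $Q$ with $10\diam Q\le\min_Qr$. Then $r\le22\diam Q$ on $Q$. The set $S:=\bigcup\partial Q$ is porous: each ball $B(x,t)$ with $t\le r(x)$ contains a ball of radius $ct$ missing $S$. A bi-Lipschitz homeomorphism of $\R^n$ fixing $\R^n\setminus D$ pointwise changes $r$ by a bounded factor, and so preserves porosity with another constant.

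We construct a $C$-bi-Lipschitz homeomorphism $\Psi$, equal to the identity outside $\{0<d<2\}$, such that
\begin{equation}\label{away}
\dist(x,P)\ge c\,r(x)\quad\text{for }x\in\Psi(S).
\end{equation}
Treat the families one at a time, starting from $\Psi=\id$. Suppose that \eqref{away} holds for the plates of the families already treated. By porosity, each box of the next family, say of scale $s$, contains a ball $B(z,c's)$ missing $\Psi(S)$. Stretch the box along the rays from $z$, fixing its boundary, so that the image of $B(z,c's/2)$ contains its plate. This can be done with a uniform bi-Lipschitz constant, simultaneously in all boxes of the family.

Compose $\Psi$ with this map. The new image of $S$ has distance at least $c''s$ from each such plate. No point $x$ has moved by more than $C\ell_{j,e}r(x)$. If $\ell_{j,e}$ is chosen small enough at this stage, \eqref{away} therefore persists for the earlier families with a smaller constant. After $2n$ stages we have \eqref{away}.

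\emph{Step 4.} Put $\theta:=\theta_0\circ\Psi$, and let the holes be the cubes $(1-\kappa)Q$ for those $Q$ which meet $\{d<3\}$. As $d\ge4$ on $K_2$, (a) and (b) hold. Let $x\in Z$. Either $d(x)\ge3$ and $\theta=\id$ on $B_x$, or $B_x\subset B(\bar x,2\kappa r(\bar x))$ for some $\bar x\in S$. In the second case, if $\kappa$ is small, $\Psi(B_x)$ lies in a ball about $\Psi(\bar x)$ which misses $P$ and on which \eqref{theta0} gives $|r(\Psi(\bar x))\nabla\theta_0-I|\le2/3$. This proves (c).
\end{proof}

\subsection{Gluing two nearby maps}

In this subsection $K$ is a nonempty compact set. A quantity is \emph{controlled} if it is bounded in terms of the numerical parameters of the statement at hand, independently of the sets and maps.

Each of Lemmas~\ref{pair}--\ref{cutoff}, Proposition~\ref{glue} and Lemma~\ref{patch} also has a \emph{bounded version}: if the energy bounds $M$, $M_1$ for the given maps are also pointwise bounds for $G$ of their gradients, then $G$ of the resulting gradient is controlled pointwise. We prove this for Lemma~\ref{pair}. It then follows for the others, because the later constructions locally use only a bounded number of compositions, inversions and rescalings.

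We first cut off a conjugate of a translation. Simply letting the translation tend to zero along a hypersurface is not enough, because of the factor $\rho^{-n}$ in Lemma~\ref{compose}. We let it tend to zero only at the holes, and then collapse the holes.

\begin{lemma}\label{pair}
Given $M,\delta>0$, there is $\sigma_0>0$ with the following property. If $0<\sigma\le\sigma_0$ and $\phi$ is an embedding with $E(\phi,K_\delta)\le M$, then there are maps $w_\xi:\R^n\to\R^n$, $|\xi|<\sigma$, continuous in $(\xi,x)$, such that
\[
w_\xi=\phi^{-1}\tau_\xi\phi\text{ on }K,\qquad w_\xi=\id\text{ outside a compact subset of }K_\delta,\qquad|w_\xi-\id|\le\delta,
\]
and $\fint E(w_\xi,K_\delta)\md\xi$ is controlled in terms of $M,\delta,\sigma$.
\end{lemma}

\begin{proof}
By scaling let $\delta=10$, and use Lemma~\ref{immersion}. Put $\Phi:=\phi\circ\theta$, $Y:=\bigcup\bar H$ and
\[
t(x):=\min\{\kappa/4,\ \dist(x,Y)/r(x)\}.
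\]
For $x\in Z$, the map $z\mapsto\Phi(x+r(x)z)$ is an embedding of $B(0,\kappa)$ with energy at most $CM$. Let $\omega$ be the corresponding function in \eqref{holder}, and let $\omega(t_0)=\kappa/4$. Then $\Phi(\frac14B_x)\supset B(\Phi(x),t_0)$. A Vitali covering by the balls $B_x$ shows that $\int_ZG(r\nabla\Phi)\md x\le CM|D|$, which is controlled.

\emph{Step 1. A translation which dies out at the holes.} For $x\in D\setminus Y$ set
\[
d(x):=\min\{t_0,\ \dist(\Phi(x),\Phi(B_x\cap Y))\},\qquad\rho(x):=(d(x)/t_0)^{1/\alpha^2}.
\]
Points of $B_x\setminus\frac14B_x$ do not affect $d(x)$. For $x$ near a given $x_0$ we may therefore replace $B_x$ by $\frac12B_{x_0}$. So $\rho(x)$ is locally a Lipschitz function of $\Phi(x)$, with constant at most $1/(\alpha^2t_0)$. From \eqref{holder} we get $t\le\omega(d)$ and $d\le Ct^\alpha$, whence
\[
c\,t^{1/\alpha^3}\le\rho\le C\,t^{1/\alpha},
\]
with constants depending only on $M$. Define $\hat w_\xi(x)\in\frac14B_x$ by
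\[
\Phi(\hat w_\xi(x))=\Phi(x)+\rho(x)\xi .
\]
If $\sigma_0$ is small, then $|\hat w_\xi(x)-x|\le\omega(\sigma\rho(x))r(x)\le t(x)r(x)/10$. Since $tr$ and $r$ are $1$-Lipschitz, $\hat w_\xi$ maps $D\setminus Y$ into itself and
\begin{equation}\label{tt}
t/2\le t\circ\hat w_\xi\le2t .
\end{equation}
We apply Lemma~\ref{compose} locally, in the rescaled balls $B_x$. It shows that $\hat w_\xi\in W^{1,p}_{\rm loc}(D\setminus Y;\R^n)$ for a.e.\ $\xi$ and, with a controlled constant,
\begin{equation}\label{weighted}
\fint G(\nabla\hat w_\xi)\md\xi\le C\,t^{-n/\alpha^3}G(r\nabla\Phi).
\end{equation}

\emph{Step 2. Collapsing the holes.} Write $H=\{\|x-x_H\|<a_H\}$. On the collar $(1+\kappa)H\setminus\bar H$ define $s(x)\in(0,1)$ and $f(x)$ by
\[
\|x-x_H\|=(1+\kappa s(x))a_H,\qquad f(x):=x_H+s(x)^q(x-x_H),\qquad q:=2p/n+\alpha^{-3}.
\]
Elsewhere in $D\setminus Y$ put $s:=1$ and $f:=\id$. By Lemma~\ref{immersion}(a), $s$ is comparable to $t$. The map $f$ is a locally bi-Lipschitz homeomorphism of $D\setminus Y$ onto $D$ minus the centers $x_H$.

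We have $\nabla f=s^qF$, where $F=I+qs^{-1}(x-x_H)\otimes\nabla s$ on the collars and $F=I$ elsewhere. Since $(x-x_H)\cdot\nabla s\ge|x-x_H||\nabla s|/\sqrt n$, we obtain $|F^{-1}|\le C$ and $|F|+\det F\le C/s$. Thus $G(F)\le Cs^{-p}$.

Put $w_\xi:=f\hat w_\xi f^{-1}$. With $x':=\hat w_\xi(x)$,
\[
\nabla w_\xi(f(x))=\big(s(x')/s(x)\big)^qF(x')\,\nabla\hat w_\xi(x)\,F(x)^{-1}.
\]
The scalar factor is bounded above and below by \eqref{tt}. Hence \eqref{alg} gives
\[
G(\nabla w_\xi(f(x)))\det\nabla f(x)\le C\,t(x)^{nq-2p}\,G(\nabla\hat w_\xi(x)).
\]
By the choice of $q$, this power of $t$ cancels the one in \eqref{weighted}. So the mean energy of $w_\xi$ is controlled.

Extend $w_\xi$ by the identity to the centers and to $\R^n\setminus D$. It is continuous in $(\xi,x)$ by \eqref{tt} and because $|w_\xi-\id|\le r$. The removability facts show that it is admissible on $K_\delta$ for a.e.\ $\xi$. Finally $\rho=1$ on $K$ and $\theta=f=\id$ on $K_2$, so $w_\xi=\phi^{-1}\tau_\xi\phi$ on $K$.

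For the bounded version take instead $w_\xi:=\phi^{-1}(\phi+\chi(\phi)\xi)$, where $0\le\chi\le1$, $\chi=1$ on $\phi(K)$ and $\supp\chi\subset\phi(K_{\delta/2})$. By \eqref{holder}, the Lipschitz constant of $\chi$ can be bounded in terms of $M$ and $\delta$.
\end{proof}

In the next two lemmas it is important that $\e$ does not depend on $M$.

\begin{lemma}\label{fill}
Given $\gamma\in(0,1)$, there is $\e>0$ with the following property. Let $h$ have energy at most $M$ on the shell $\{1-\gamma<\|x\|<1+\gamma\}$, and let $|h-\id|\le\e$. Then there is a map of controlled energy on $\{\|x\|<1+\gamma\}$ which equals $h$ for $\|x\|\ge1$ and sends $\{\|x\|\le1\}$ into $\{\|x\|\le2\}$.
\end{lemma}

\begin{proof}
Introduce the level $l(x):=15+a^{-1}\log\|x\|$, with $a>0$ so small that $\{-5\le l\le35\}$ lies in the shell. The dilation $\mu(x):=e^{20a}x$ raises the level by $20$. Let $\beta$ be a radial bi-Lipschitz homeomorphism equal to $\id$ for $l\le4$ and to $\mu$ for $l\ge6$. Choose $\delta$ so that, on $\{-4\le l\le34\}$, a displacement by $\delta$ changes the level by less than $1/100$. For small $\e\le\delta$, Lemma~\ref{stable}(a) shows that $h$ embeds $\{-3<l<33\}$ onto a set containing $\{-2<l<32\}$.

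Apply Lemma~\ref{pair} to $h$ and to $h^{-1}$, with a common small $\sigma\le\delta$. We get families $w_\zeta$, $w'_\xi$ with
\[
w_\zeta=h^{-1}\tau_\zeta h\ \text{ on }\{|l-3|\le\tfrac12\},\qquad w'_\xi=h\tau_\xi h^{-1}\ \text{ on }\{|l-27|\le\tfrac12\}.
\]
They move points by at most $\delta$, and they are the identity for $|l-3|\ge1$ and for $|l-27|\ge1$, respectively. Let $\chi$ be a Lipschitz cut-off function, equal to $1$ for $21\le l\le29$ and to $0$ unless $20.5<l<29.5$. We may assume that $\tilde\tau_\xi:=\id+\chi\xi$ is $2$-bi-Lipschitz for $|\xi|\le\sigma$. Define
\[
v:=\begin{cases}
\mu^{-1}\,h\,\tilde\tau_\xi\,\mu\,w_\zeta&\text{for }-1<l\le3,\\
\mu^{-1}\,h\,\tau_\xi\,\mu\,\beta^{-1}\,h^{-1}\,\tau_\zeta\,\beta\,h&\text{for }3\le l\le7,\\
\mu^{-1}\,w'_\xi\,\tilde\tau_\zeta\,\mu\,h&\text{for }7\le l<21.
\end{cases}
\]
Near $l=3$ both $\beta$ and $\beta^{-1}$ act as the identity, so the first two formulas agree. Near $l=7$ they act as $\mu$ and $\mu^{-1}$, so the last two agree.

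For $l<2$ and for $l>8.25$, $v$ is $h$ composed with uniformly bi-Lipschitz maps. For $1.5<l<8.5$, the maps $\tilde\tau_\xi$, $\tilde\tau_\zeta$ act as translations. There \eqref{generic} shows that the mean energy over $(\xi,\zeta)$ is controlled: average first in $\xi$ for the first formula, first in $\zeta$ for the third, and use \eqref{generic} twice for the second. Fix $(\xi,\zeta)$ for which $v$ has controlled energy.

Now $v=h$ for $l\ge10$, and $v=\mu^{-1}h\mu=\mu^{-1}v\mu$ for $|l|<1/2$. Extend $v$ outwards by $h$, inwards by the rule $v=\mu^{-1}v\mu$, and put $v(0):=0$. The energies of the successive shells form a geometric series, and the origin is removable. The formulas also give the claimed inclusion.
\end{proof}

\begin{lemma}\label{cutoff}
Given $\delta>0$, there is $\e>0$ with the following property. If $E(h,K_\delta)\le M$ and $|h-\id|\le\e$, then there is a map $\tilde h$ of controlled energy on $K_\delta$, equal to $h$ on $K$ and to $\id$ outside a compact subset of $K_\delta$, with $|\tilde h-\id|\le\delta$.
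\end{lemma}

\begin{proof}
Let $\delta=10$, use Lemma~\ref{immersion}, and assume $L\e<\kappa/4$. For $x\in Z$ and $x'\in\frac12B_x$, property (c) gives a unique $\tilde h(x')\in B_x$ with $\theta(\tilde h(x'))=h(\theta(x'))$. It satisfies $|\tilde h(x')-x'|\le L\e r(x)$, and so does not depend on the choice of $x$. Moreover $E(\tilde h,\frac12B_x)\le CMr(x)^n$, and $\tilde h=h$ on $K$.

The balls $\frac12B_x$ with $x\in\partial H$ cover the shell between $(1-\kappa)H$ and $(1+\kappa)H$. After rescaling $H$ to $\{\|x\|<1\}$, the map $\tilde h$ has displacement at most $C\e$ and energy at most $CM$ on this shell. For small $\e$ we redefine $\tilde h$ inside each $H$ by Lemma~\ref{fill}. The energy on $D$ is then a controlled multiple of $|D|\le M$, and $|\tilde h-\id|\le r$. Extend $\tilde h$ by the identity.
\end{proof}

\begin{proposition}\label{glue}
Given $M,\delta,\eta>0$, there is $\e=\e(M,\delta,\eta)>0$ with the following property. Let $h_0$ be an embedding with $E(h_0,K_\delta)\le M$, let $E(h_1,K_\delta)\le M_1$, and let $|h_1-h_0|\le\e$. Then there is a map $v$ on $K_\delta$, with energy controlled in terms of $M,M_1,\delta,\eta$, such that
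\[
v=h_1\text{ on }K,\qquad v=h_0\text{ outside a compact subset of }K_\delta,\qquad|v-h_0|\le\eta .
\]
\end{proposition}

\begin{proof}
Let $\omega$ be as in \eqref{holder} for $h_0$. Decreasing $\delta$, we may assume $\omega(\delta/5)\le\eta$. Put $l:=10\dist(\cdot,K)/\delta$ and $Y:=h_0(\{l=4\})$. By \eqref{holder} there is $t\in(0,\eta/2)$, depending only on $M,\delta,\eta$, with $Y_{5t}\subset h_0(\{3<l<5\})$. Lemma~\ref{pair}, applied to $h_0^{-1}$, gives maps $w_\xi$ with
\[
w_\xi=h_0\tau_\xi h_0^{-1}\text{ on }\overline{Y_t},\qquad w_\xi=\id\text{ outside }Y_{2t},\qquad|w_\xi-\id|\le t .
\]
Take Lipschitz cut-off functions $\chi_0,\chi_1$, with $\chi_0=1$ for $l\le8$ and $\chi_0=0$ for $l\ge9$, and with $\chi_1=1$ on $Y_{3t}$ and $\chi_1=0$ outside $Y_{4t}$.

Choose $\e=\sigma<\min\{t/2,\delta/20,\sigma_0\}$ so small that for $|\zeta|\le\sigma$ the following holds. The maps $\id+\chi_i\zeta$ are $2$-bi-Lipschitz. The map $k_\zeta:=h_0^{-1}\tau_\zeta h_1$ is defined on $\{l<7\}$, and it is as close to the identity as Lemma~\ref{cutoff} requires for the width $\delta/10$. By \eqref{holder}, this choice does not involve $M_1$.

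By \eqref{generic} and Fubini's theorem we can fix $\zeta$ such that
\begin{equation}\label{zeta}
E(k_\zeta,\{l<7\})+\fint E\big(w_\xi\tau_\zeta h_1,\ h_1^{-1}(Y_{3t})\big)\md\xi
\end{equation}
is controlled. Lemma~\ref{cutoff} gives $\tilde k$ of controlled energy, equal to $k_\zeta$ for $l\le5$ and to $\id$ for $l\ge6$, with $|\tilde k-\id|\le\delta/10$. Set
\[
v:=\begin{cases}
w_\xi\circ(\id+\chi_1\zeta)\circ h_1&\text{for }l\le4,\\
h_0\circ(\id+\chi_0\xi)\circ\tilde k&\text{for }4\le l<10.
\end{cases}
\]
Near $l=4$ both formulas equal $h_0\tau_\xi h_0^{-1}\tau_\zeta h_1$. Since $h_0(K)$ misses $Y_{5t}$, $h_1(K)$ misses $Y_{4t}$, and so $v=h_1$ on $K$. Also $v=h_0$ for $l\ge9$, and $|v-h_0|\le\max\{t+2\sigma,\omega(\delta/5)\}\le\eta$.

The first formula is $w_\xi\tau_\zeta h_1$ on $h_1^{-1}(Y_{3t})$, and it is $(\id+\chi_1\zeta)h_1$ where $\dist(h_1,Y)>2t+\sigma$. The second is $h_0\tau_\xi\tilde k$ for $l<7$ and $h_0(\id+\chi_0\xi)$ for $l>6$. By \eqref{zeta} and \eqref{generic}, the mean over $\xi$ of the energy of $v$ is controlled. Choose $\xi$ accordingly.
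\end{proof}

\subsection{Patching and compactness}

The Whitney cubes of an open set $U\ne\R^n$ are the maximal closed dyadic cubes $Q$ with $100\diam Q\le\dist(Q,\R^n\setminus U)$. This distance is then at most $202\diam Q$. Let $\ell(Q)$ denote the side length. Two cubes are \emph{one step} apart if $4Q\cap4Q'\ne\emptyset$, and their sides then differ by a factor of at most $2$. Each cube has fewer than $N=N(n)$ such neighbors. Hence the cubes can be given colors $1,\dots,N$ so that distinct neighbors have different colors.

\begin{lemma}\label{patch}
Given $M$, there are $\e\in(0,1)$ and $M'$ with the following property. Let $\cW$ be a family of Whitney cubes of $U$ and let $u$ be a map on $\bigcup_\cW4Q$. Suppose that each $Q\in\cW$ carries an embedding $w_Q$ of $4Q$ with
\[
E(w_Q,4Q)\le M|Q|,\qquad|w_Q-u|\le\e\ell(Q).
\]
Call $Q$ \emph{coherent} if the embeddings carried by the cubes within $N$ steps of $Q$ are restrictions of a single map. Then there is $v\in W^{1,p}_{\rm loc}(\bigcup_\cW2Q;\R^n)$ such that $E(v,2Q)\le M'|Q|$ and $|v-u|\le\ell(Q)$ on $2Q$ for all $Q\in\cW$, and $v=w_Q$ on $2Q$ if $Q$ is coherent.
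\end{lemma}

\begin{proof}
Put $a_i:=3-i/N$, $\delta:=1/(4N)$ and $\e_N:=1$. Going downwards, choose $\e_i\le\e_{i+1}/2$ such that $3\e_i\le\e(M,\delta,\e_{i+1}/2)$, in the notation of Proposition~\ref{glue}. Let $\e:=\e_0$.

By induction on $i$ we construct maps $\tilde w_Q$ on $4Q$, for the cubes of color at most $i$, such that
\[
|\tilde w_Q-u|\le\e_i\ell(Q),\qquad E(\tilde w_Q,4Q)\le M_i|Q|,
\]
with $M_i$ depending only on $M$. We also require that their restrictions to the cubes $a_iQ$ form a single map $v_i$. For $i=0$ there is nothing to do.

Let $Q$ have color $i+1$. Let $K$ be the intersection of $\overline{a_{i+1}Q}$ with the union of the cubes $\overline{a_{i+1}Q'}$ of smaller color. If $K=\emptyset$ or $v_i=w_Q$ on $K$, put $\tilde w_Q:=w_Q$. Otherwise note that both $v_i$ and $w_Q$ are defined on $K_{\delta\ell(Q)}$. There $|v_i-w_Q|\le3\e_i\ell(Q)$, and $v_i$ has energy at most $CM_i|Q|$. Apply Proposition~\ref{glue}, rescaled by $\ell(Q)$, with $h_0=w_Q$ and $h_1=v_i$. Extending the result by $w_Q$, we get $\tilde w_Q$ with $\tilde w_Q=v_i$ on $K$ and with the required bounds. Enlarged cubes of the same color are disjoint, so the induction continues.

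Take $v:=v_N$. By induction on the color $i$ of $Q$, we have $\tilde w_Q=w_Q$ whenever the embeddings within $i$ steps of $Q$ are restrictions of a single map. This gives the last assertion.
\end{proof}

\begin{lemma}\label{compact}
Let $M,\e>0$, $b\in[1,+\infty]$ and $B:=B(0,1)$. For all sufficiently large $\Lambda$ the following holds. If $u\in W^{1,p}(B;\R^n)$ and $\int_BG^b_\Lambda(\nabla u)\md x\le M$, then there is $w$ with $|w-u|\le\e$, $E(w,B)\le M$, $G(\nabla w)\le b$ a.e., and
\begin{equation}\label{local}
E(w,B(x,t))\le\int_{B(x,2t)}G^b_\Lambda(\nabla u)+t^n\quad\text{whenever }t\ge\e\text{ and }B(x,2t)\subset B .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $u_k$ are counterexamples with mean zero and $\Lambda_k\to\infty$. Since $G^b_\Lambda\ge|\cdot|^p$, a subsequence converges to some $w$ weakly in $W^{1,p}$ and uniformly, and its gradients generate a measure $\nu$. The functions $G^b_\Lambda$ are lower semicontinuous and increase to $G^b$. By \eqref{jensen}, \eqref{lsc} and monotone convergence,
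\[
E(w,O)\le\int_O\A{\nu_x,G^b}\md x\le\liminf_{k\to\infty}\int_OG^b_{\Lambda_k}(\nabla u_k)\md x
\]
for open $O\subset B$. In particular $E(w,B)\le M$, and $G(\nabla w)\le b$ a.e.\ because $\nu_x$ is carried by $\{G\le b\}$.

For large $k$, the pair $(u_k,w)$ must therefore violate \eqref{local} on some ball $B(x_k,t_k)$. We may assume $x_k\to x$ and $t_k\to t\ge\e$. Eventually $B(x_k,t_k)\subset B(x,3t/2)\subset B(x_k,2t_k)$. The last display with $O=B(x,3t/2)$ then gives a contradiction.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{THM3}]
We first fix the constants. A number $C_1=C_1(n)$ appears in Step~3. Put $M:=C_1\lambda$ if $b=+\infty$, and $M:=C_1\lambda+b$ otherwise. Let $\e_1$ and $M'\ge M$ be given by Lemma~\ref{patch}, in its bounded version if $b$ is finite. Fix an integer $m\ge\max\{8,M'\}$. Choose
\[
\e_2\le4^{-m}\e_1/(6\sqrt n)
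\]
so small that Lemma~\ref{stable}(a) applies with closeness $3\e_2$, width $1/2$ and energy $2^{n+1}\lambda|B(0,1)|$. Take $\Lambda>2\lambda$ from Lemma~\ref{compact}, for the bound $2\lambda|B(0,1)|$ and the accuracy $\e_2$. Finally put $\e:=\e_2/16$.

\emph{Step 1. The bad set.} Extend $g$ by zero to $\R^n$. Let $U$ be the union of all open balls on which the mean of $g$ exceeds $2\lambda$; the set in the statement will be $U\cap O$. By Vitali's covering lemma and Lebesgue's differentiation theorem,
\begin{equation}\label{weak}
\lambda|U|\le5^n\Theta,\qquad g\le2\lambda\text{ a.e.\ outside }U .
\end{equation}
The mean of $g$ is at most $2\lambda$ on every ball not contained in $U$. Hence it is at most $C(n)\lambda$ on every ball containing a Whitney cube of $U$.

Every Whitney cube has volume at most $5^nc_0R^n$. Fix $c_0$ so small that the cubes $4Q'$, with $Q'$ within $N$ steps of a given $Q$, have a union of diameter less than $R/8$. Let $\cW$ consist of the Whitney cubes meeting $X_{R/2}$. Then $4Q\subset O$ for $Q\in\cW$.

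\emph{Step 2. Random clusters.} Choose $j\in\{0,\dots,m-1\}$ and $z\in[0,1)^n$ independently and uniformly. If $\ell(Q)=2^k$, let $s(Q):=2^{k'}$, where $k+m\le k'<k+2m$ and $k'\equiv j$ modulo $m$. Let $P(Q)$ be the half-open cube of side $s(Q)$, with vertices in $s(Q)(z+\Z^n)$, which contains the center $x_Q$ of $Q$. The cubes of $\cW$ with the same $P(Q)$ form a \emph{cluster}. Call $Q$ \emph{exposed} if some cube of $\cW$ within $N$ steps of it belongs to another cluster.

The sides of the cubes within $N$ steps of $Q$ differ from $\ell(Q)$ by a factor of at most $2^N$. So they have the same value of $s$, except with probability at most $2N/m$. Their centers lie within $C\ell(Q)\le C2^{-m}s(Q)$ of $x_Q$, so the grid separates them with probability at most $C2^{-m}$. Thus each cube is exposed with probability at most $C(n)/m$, and we can fix $j,z$ such that
\begin{equation}\label{exposed}
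\sum_{Q\text{ exposed}}|Q|\le\frac{C(n)}m|U| .
\end{equation}

\emph{Step 3. One embedding for each cluster.} Consider a cluster with $s(Q)=s$. Since $m\ge8$, there is $x_0\notin U$ within distance $\sqrt n\,s$ of the center of one of its cubes. Put $R_0:=6\sqrt n\,s$. For each $Q$ in the cluster and $t:=2\diam Q$ we have
\begin{equation}\label{geometry}
4Q\subset B(x_Q,t),\qquad B(x_Q,2t)\subset B(x_0,R_0/2),\qquad\e_2R_0\le\e_1\ell(Q)\le t .
\end{equation}
If $R_0\ge R/16$, or if $B(x_0,R_0)$ misses $X$, we put $w_Q:=y|_{4Q}$ throughout the cluster. In both cases $|w_Q-u|\le\e_2R_0$.

In the remaining case $B(x_0,R_0)\subset X_{R/8}$. Put $R_i:=2^iR_0$ and let $i_*\ge1$ satisfy $R/16\le R_{i_*}<R/8$. The balls $B(x_0,R_i)$, $i\le i_*$, lie in $O$, and the mean of $g$ on each is at most $2\lambda$. For $i<i_*$ let $w_i$ be given by Lemma~\ref{compact}, rescaled to $B(x_0,R_i)$. Let $w_{i_*}:=y$. For all $i\le i_*$,
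\[
|w_i-u|\le\e_2R_i\text{ on }B(x_0,R_i),\qquad E(w_i,B(x_0,R_i))\le2\lambda|B(x_0,R_i)| .
\]
Hence $|w_i-w_{i+1}|\le3\e_2R_i$ on $B(x_0,R_i)$. If $w_{i+1}$ is injective on this ball, then $w_i$ is injective on $B(x_0,R_i/2)$ by Lemma~\ref{stable}(a). Since $y$ is injective, descending induction shows that $w_0$ is injective on $B(x_0,R_0/2)$. Put $w_Q:=w_0|_{4Q}$ throughout the cluster.

In every case, \eqref{geometry}, \eqref{local} and Step~1 give
\begin{equation}\label{good}
|w_Q-u|\le\e_1\ell(Q),\qquad E(w_Q,4Q)\le\int_{B(x_Q,2t)}g+t^n\le C_1\lambda|Q|,\qquad G(\nabla w_Q)\le b\ \text{ a.e.}
\end{equation}
Here $C_1$ depends only on $n$, and in particular not on $m$.

\emph{Step 4. Patching.} Let $\hat v$ be given by Lemma~\ref{patch}. If $Q\in\cW$ is not contained in $X_{R/4}$, then all cubes within $N$ steps of it miss $X_{R/8}$ and so carry $y$. Therefore $\hat v=y=u$ on $2Q$. Define $v:=\hat v$ on $U\cap X_{R/2}$ and $v:=u$ elsewhere in $O$. Then $v-u$, extended by zero, is locally Sobolev in $U$ and is bounded by $\dist(\cdot,\R^n\setminus U)$.

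Cubes which are not exposed are coherent. Using \eqref{good} on them, \eqref{exposed} on the others, and $v=y$ outside $X_{R/2}$, we get
\[
\int_{U\cap O}G(\nabla v)\md x\le C_1\lambda|U|+\frac{C(n)M'}m|U|+\int_Ug\md x\le C(n)\Theta .
\]
The last inequality follows from $m\ge M'$, $\int_Ug\le\lambda|U|+\Theta$ and \eqref{weak}. By removability, $v\in W^{1,p}_{\rm loc}(O;\R^n)$, and $\nabla v=\nabla u$ a.e.\ outside $U$. There $G^b_\Lambda(\nabla u)\le2\lambda<\Lambda$, which forces $G(\nabla u)=G^b_\Lambda(\nabla u)\le b$. This proves \eqref{trunc}. For finite $b$ we can take $b':=M'$. Finally, $v$ is a homeomorphism onto $y(O)$ by Lemma~\ref{stable}(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR}]
Take $O=\R^n$, $y(x)=Ax$, $b=\max_SG$ and $\lambda=2b$. Then $\{g>\lambda\}\subset\{\nabla u\notin S\}$ and $g\le(\Lambda+b)(1+|\nabla u|^p)$. The assumptions of Theorem~\ref{THM3} hold for large $R$. The gradients of $v$ and $v^{-1}$ are bounded in terms of $b'$, and the estimate follows from \eqref{trunc}.
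\end{proof}

The next two subsections prove Theorems~\ref{THM1} and~\ref{THM2}. When $p=\infty$, we form $G$ with the exponent $n+1$.

\subsection{Necessity of the conditions}

Let $\{y_k\}$ be bounded in $\cH^p(\Omega)$ and let its gradients generate $\nu$. A subsequence converges weakly (weakly* if $p=\infty$) and uniformly to some $y$. Conditions \eqref{kp1} and \eqref{kp2} hold by \cite{kp91,kp94}, and \eqref{moment} follows from \eqref{lsc}. If $p=\infty$, the gradients stay in a compact subset of $\Rp$, which then carries $\nu_x$.

For distinct $x,x'\in\Omega$ choose $t>0$ with $\omega(t)\le\min\{|x-x'|,\dist(x,\partial\Omega)\}$, where $\omega$ corresponds to a common energy bound. By \eqref{holder} and injectivity, $|y_k(x)-y_k(x')|\ge t$ for all $k$. Hence $y$ is injective.\hfill$\Box$

\subsection{Sufficiency of the conditions}

By \cite{kp91,kp94} there is a sequence $u_k\wto y$ whose gradients generate $\nu$; take any such sequence. By the decomposition lemma we may assume that $\{|\nabla u_k|^p\}$ is equi-integrable. For $p=\infty$ this is automatic with the exponent $n+1$. We have $u_k\to y$ uniformly, and $y$ is admissible by \eqref{jensen}.

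Fix $\gamma>0$ and an open $\Omega'\Subset\Omega$ with $|\Omega\setminus\Omega'|<\gamma$. Put $X:=\overline{\Omega'}$ and $R:=\dist(X,\partial\Omega)$. Take $\chi_k\in C_c^\infty(\Omega';[0,1])$ such that the sets $\{\chi_k=1\}$ exhaust $\Omega'$, so slowly that $\|\nabla\chi_k\|_{L^\infty}\|u_k-y\|_{L^\infty}\to0$. The maps $\tilde u_k:=y+\chi_k(u_k-y)$ retain the equi-integrability and converge uniformly to $y$. Their gradients generate the measure $\tilde\nu$ which equals $\nu_x$ in $\Omega'$ and $\delta_{\nabla y(x)}$ elsewhere. Let $g_k$ and $\Theta_k$ be the quantities of Theorem~\ref{THM3} for $u=\tilde u_k$.

Suppose first that $p<\infty$, and take $b=+\infty$. For fixed $\lambda$ and $\Lambda=\Lambda(\lambda)$, the function $G^b_\Lambda\le G$ is continuous and has $p$-growth. Since $g\le2(g-\lambda/2)$ where $g>\lambda$,
\[
\limsup_{k\to\infty}\Theta_k\le2\int_\Omega\int_{\Rm}\big(G(A)+G(\nabla y(x))-\lambda/2\big)_+\tilde\nu_x(\mathrm dA)\md x .
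\]
The right-hand side does not involve $\Lambda$, and it tends to zero as $\lambda\to\infty$ by \eqref{moment}. Fix $\lambda$ which makes it smaller than $\min\{\gamma,c_0R^n\}$. For large $k$, Theorem~\ref{THM3} gives homeomorphisms $v_k:\Omega\to y(\Omega)$ equal to $y$ near $\partial\Omega$. By \eqref{trunc} and \eqref{jensen},
\[
\limsup_{k\to\infty}|\{v_k\ne u_k\}|\le(1+C_0)\gamma,\qquad\limsup_{k\to\infty}E(v_k,\Omega)\le\int_\Omega\A{\nu_x,G}\md x+C_0\gamma .
\]
Let $\gamma\to0$ and take a diagonal sequence $\{y_k\}$. It satisfies \eqref{lusin}, so its gradients generate $\nu$. Subtracting the convergent integrals of $\min\{G(\nabla y_k),T\}$ from the energies, we find
\[
\limsup_{k\to\infty}\int_\Omega(G(\nabla y_k)-T)_+\md x\le\int_\Omega\A{\nu_x,(G-T)_+}\md x .
\]
The right-hand side tends to zero as $T\to\infty$, so $\{G(\nabla y_k)\}$ is equi-integrable. This proves Theorem~\ref{THM1}.

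If $p=\infty$, choose a finite $b$ such that $G\le b-1$ on the supports of the $\nu_x$, and put $\lambda:=2b$. By \eqref{jensen}, $G(\nabla y)\le b-1$. The set $\{g_k>\lambda\}$ lies in $\{G(\nabla\tilde u_k)>b\}$, whose measure tends to zero. Since $\{g_k\}$ is equi-integrable, $\Theta_k\to0$. Theorem~\ref{THM3} now gives $v_k$ with $G(\nabla v_k)\le b'$, where $b'$ does not depend on $\gamma$. The diagonal sequence is thus bounded in $\cH^\infty(\Omega)$, which proves Theorem~\ref{THM2}.\hfill$\Box$

\subsection{Stored energies}

\begin{proof}[Proof of Theorem~\ref{THM4}]
We begin with the first equality in (c). The numbers $m_j:=\inf_y\int_\Omega W_j(\nabla y)\md x$ increase to some $m_\infty\le\inf J$. Suppose that $m_\infty<\infty$, and choose competitors $u_j$ with $\int_\Omega W_j(\nabla u_j)\md x\le m_j+1/j$. They are bounded in $W^{1,p}$. A subsequence converges weakly to a competitor $y$, and its gradients generate a measure $\nu$. By \eqref{lsc} and monotone convergence,
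\[
\int_\Omega\A{\nu_x,W}\md x\le m_\infty .
\]
Thus \eqref{moment} holds, and $y$ is admissible by \eqref{jensen}. Its extension by $y_0$ is injective by Lemma~\ref{stable}(b). Theorem~\ref{THM1} supplies competitors $y_k$ whose gradients generate $\nu$, with $\{W(\nabla y_k)\}$ equi-integrable. Hence $J(y_k)\to\int_\Omega\A{\nu_x,W}\md x$, and $\inf J\le m_\infty$.

For $\Omega=(0,1)^n$ and $y_0(x)=Ax$ we have $m_j=QW_j(A)$ by Dacorogna's formula \cite{dacorogna}. This proves (a) when $\det A>0$. If $\det A\le0$ and $m_\infty$ were finite, the limit $y$ above would still be admissible, and so $\det A=\int_\Omega\det\nabla y\md x>0$. Hence both sides of (a) are infinite in this case.

By (a), $\int_\Omega Q_pW(\nabla y)\md x$ is a supremum of coercive, sequentially weakly lower semicontinuous functionals, so it attains its minimum. This minimum is at most $\inf J$. It is also at least $\inf_y\int_\Omega QW_j(\nabla y)\md x$, which equals $m_j$ by the classical relaxation theorem \cite{dacorogna}. This completes (c).

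In (b), (1) implies (2) by (a), and (2) implies (3) by \eqref{kp2} and monotone convergence. Next, (3) implies (4) by \eqref{lsc}, since almost every $\nu_x$ of a gradient Young measure is a homogeneous gradient Young measure \cite{kp94}. Finally, (4) implies (1) by \cite{bm}.
\end{proof}

\end{document}
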